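# Nonlinear stability of the Boltzmann equation in rough, singular and confining potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic stability of the Maxwellian for the cutoff Boltzmann equation in external potentials that may be unbounded and whose force need not be Lipschitz. On the torus we obtain exponential convergence for log-Lipschitz forces and for repulsive point singularities. In the whole space we obtain nonlinear stability, with the sharp algebraic exponent, for a class of confining potentials. This class includes all harmonic traps and all compactly supported perturbations of radial power-law traps. The initial perturbation may have arbitrarily large amplitude, provided it is small in $L^1$.

## 1. Introduction

Let $d\ge3$. We study
$$DF=Q(F,F):=Q^+(F,F)-\nu(F)F,\qquad D=\partial_t+v\cdot\nabla_x-\nabla\Phi\cdot\nabla_v \tag{1}$$
for $z=(x,v)\in\Omega\times\mathbb R^d$. Here
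$$Q^+(f_1,f_2)=\iint Bf_1(v_*')f_2(v')\,d\omega\,dv_*,\qquad \nu(f)=\iint Bf(v_*)\,d\omega\,dv_*,$$
with $\xi=v-v_*$, $v'=v-(\xi\cdot\omega)\omega$ and $v_*'=v_*+(\xi\cdot\omega)\omega$. The kernel satisfies Grad's cutoff assumption:
$$B=|\xi|^\gamma q(|\hat\xi\cdot\omega|),\qquad -d<\gamma\le1,\qquad 0\le q(s)\le Cs,\qquad \bar q:=\int_{\mathbb S^{d-1}} q\,d\omega>0.$$
Put
$$H=\tfrac12|v|^2+\Phi(x),\qquad M=e^{-H},\qquad g=F-M.$$
We normalise $\Phi\ge1$. Adding a constant to $\Phi$ amounts to multiplying $F$ and $q$ by constants.

### Previous results

**Bounded potentials.** Kim [1] proved exponential decay on $\mathbb T^d$ for $\Phi\in C^3$ and hard potentials, when $M^{-1/2}H^{\beta/2}g_0$ is small in $L^\infty$. (He states only integrability of $q$, but uses Grad's pointwise kernel bound.) Wang and Wang [2] allowed large amplitude on $\mathbb T^3$, with smallness in $L^2$. Kim and Lee [3] treated bounded domains with diffuse reflection. All three papers require a bounded $C^3$ potential and use Asano's transversality theorem for the derivative of the flow.

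**Confining potentials.** Here the collision frequency is proportional to $e^{-\Phi}$ and vanishes at infinity. The results I know for (1) are linear; see Tabata [4], and [5, 6] for models without this degeneracy. He, Ji and Li [7] recently proved algebraic decay of the linearised equation for $\Phi=|x|^p/p$ with $p>2$ and for $\Phi=\langle x\rangle^p/p$ with $1<p<2$. They leave the nonlinear problem open and do not claim that their rate is sharp. For the Landau equation in the isotropic harmonic trap, nonlinear stability is due to Cao, He and Ji [8].

### Hypotheses

We assume throughout that $\Phi\in C^1(\Omega)$ and that, uniformly on compact subsets of $\Omega$,
$$|\nabla\Phi(x)-\nabla\Phi(y)|=o(r\log^2r)\qquad\text{as } r=|x-y|\to0. \tag{2}$$
This holds if $\Phi\in C^{1,1}_{\rm loc}$, or merely if $\Delta\Phi\in L^\infty_{\rm loc}$. With any higher power of the logarithm, characteristics need not be unique. We write $Z_t=(X_t,V_t)$ for the Hamiltonian flow and consider two settings.

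**(Per)** $\Omega=\mathbb T^d\setminus\Sigma$, where $\Sigma$ is finite and possibly empty. Near each $x_0\in\Sigma$ we have $(x-x_0)\cdot\nabla\Phi\le-c\Phi$ with $c>0$. Repulsive Coulomb centres are an example.

**(Conf)** $\Omega=\mathbb R^d$ and $\liminf_{|x|\to\infty}x\cdot\nabla\Phi/\Phi\ge p>0$. Moreover there are $m_0,c,C>0$ such that, for all $(x,v)$ and $t\ge0$,
$$\int_0^te^{-\Phi(X_s(x,v))}\,ds\ge cH^{-m_0}e^{-\Phi(x)}\,t-C. \tag{R}$$

Condition (R) holds if each orbit spends at least a fraction $cH^{-m_0}$ of its time near or below its initial potential level. Say that a profile $\phi$ has *order* $p>0$ if it is $C^2$ for large $r$ and, as $r\to\infty$,
$$r^{1-p}\phi'(r)\to\ell>0,\qquad r^{2-p}\phi''(r)\to(p-1)\ell.$$

**Proposition 1.1.** A potential $\Phi\ge1$ satisfying (2) satisfies (Conf) in each of the following cases.

(a) Outside some ball, $\Phi(x)=\phi(|x|)$ with $\phi$ of order $p$.

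(b) $\Phi(x)=\sum_j\phi_j(|x^j|)$, where the $x^j$ are the components of $x$ in an orthogonal decomposition of $\mathbb R^d$, each $\phi_j$ has some order $p_j$, and $p=\min p_j$.

Case (a) contains the potentials of [7] and their compactly supported perturbations of any size. Case (b) contains all positive definite quadratic potentials.

Let $\mathcal N$ be the space of $\psi\in L^2(M\,dz)$ such that, for every $t$, the function $\psi\circ Z_t$ has the form $\mathsf a(x)+\mathsf b(x)\cdot v+\mathsf c(x)|v|^2$. These functions give the conservation laws of (1), and are described in Lemma 2.3. We call $F_0=M+g_0$ *admissible* if
$$F_0\ge0\qquad\text{and}\qquad\int g_0\psi\,dz=0\quad\text{for all }\psi\in\mathcal N.$$
The second condition is necessary for the decay asserted below. On the torus it is the mass, energy and momentum normalisation of [1, 2].

A *solution* is a function $F\ge0$ that satisfies (1) in integrated form along almost every characteristic, and that on each bounded time interval is bounded by $CM^\alpha$ for some $C,\alpha>0$.

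### Results

**Theorem 1 (periodic box).** Assume (Per) and $0\le\gamma\le1$. Let $0<\theta<1$ and $k>\frac12$, and put $\|g\|=\|M^{-\theta}H^kg\|_\infty$. There is $\lambda_0>0$ with the following property. For every $A>0$ there are $\varepsilon,C>0$ such that each admissible $F_0$ with $\|g_0\|\le A$ and $\|g_0\|_{L^1}\le\varepsilon$ has a unique global solution, and
$$\|g(t)\|\le Ce^{-\lambda_0t}\|g_0\|.$$

**Theorem 2 (confining potentials).** Assume (Conf) and $-d<\gamma\le1$, and put $\kappa_*=2/(p+2)$. There is $\theta_0<1$ with the following property. Let
$$\theta_0<\theta\le1,\qquad 0<\alpha\le\tfrac34,\qquad b>0,\qquad \alpha+\kappa_*b<\theta,$$
and put $\|g\|=\|M^{-\theta}g\|_\infty$. For every $A>0$ there are $\varepsilon,C>0$ such that each admissible $F_0$ with $\|g_0\|\le A$ and $\|g_0\|_{L^1}\le\varepsilon$ has a unique global solution, and
$$|F(t)-M|\le C\|g_0\|\,\langle t\rangle^{-b}M^\alpha .$$
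The same statement holds under (Per), with $\kappa_*=0$.

In particular, every exponent $b<\theta(p+2)/2$ is attained in $L^1$. These exponents cannot be improved.

**Theorem 3 (sharpness).** In Theorem 2, suppose that $\Phi=c_1|x|^p+c_2$ outside a ball and that $\theta_0<\theta<1$. There are admissible data with $\|g_0\|$ arbitrarily small whose solutions satisfy, for all $0\le\alpha<\theta$ and $1\le r\le\infty$,
$$\|M^{-\alpha}g(t)\|_{L^r}\ge t^{-(\theta-\alpha)/\kappa_*-o(1)}\qquad(t\to\infty).$$

For $\theta=\frac12$ and $\Phi\in C^3(\mathbb T^d)$, Theorem 1 gives the decay theorems of [1, 2]. It extends them to non-Lipschitz forces, to potentials of infinite height, and to every Gaussian tail with $\theta\in(0,1)$. To my knowledge, Theorem 2 is the first nonlinear stability theorem for (1) in a confining potential. Its exponent agrees with the linear exponent of [7], and it also covers soft potentials.

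I do not know whether (R) can be removed. The value of $\theta_0$ is not optimised, and rotating or time-periodic Maxwellians are not treated.

### Method

Three arguments carry the proof.

1. Velocity averaging and Hölder continuity of the flow give $L^1$–$L^\infty$ smoothing after a fixed number of collisions (§4). This replaces Asano's theorem. Iterated averaging without a force appears in [9].
2. Far from the centre of a trap, the perturbation exceeds $M$, so damping does not dominate the quadratic term. We construct a time-dependent barrier that controls this region (§5). The virial estimate it uses is a trajectory version of the weight transfer in [7, 8].
3. An induction on the excess above a level handles large amplitudes (§6). As in [2, 10], we keep $\nu(F)$ as a damping term.

The proof closes with a compactness argument in the spirit of Guo [11] and Kim [1].

Constants may depend on $\Phi$, $B$ and the fixed exponents. Inequalities between functions hold for each $t$ and almost every $z$. We write $\langle y\rangle=(1+|y|^2)^{1/2}$.

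## 2. Characteristics

Integrating the hypotheses along rays shows that $\Phi\to\infty$ at $\Sigma$ under (Per), and that $\Phi\ge c|x|^{p'}$ for each $0<p'<p$ under (Conf). Hence the sets $\{H\le R\}$ are compact, and $H^nM^\alpha$ is integrable for all $n$ and all $\alpha>0$.

**Lemma 2.1.** The flow is global, unique and measure preserving. For every $\zeta<1$, the map $Z_t$ is $\zeta$-Hölder on $\{H\le R\}$, uniformly for $|t|\le T$.

*Proof.* Peano's theorem and conservation of $H$ give global trajectories. We use an anisotropic distance, as in [12]. Fix $\eta>0$ and put $L=\eta|\log r|$. For small $r$, (2) gives
$$|\nabla\Phi(x)-\nabla\Phi(y)|\le L^2(|x-y|+r)\qquad\text{on }\{\Phi\le R\}.$$
Let $Y$ be the difference of the positions of two trajectories, lifted to $\mathbb R^d$. Then $\Delta=L(|Y|+r)+|\dot Y|$ satisfies $|\dot\Delta|\le L\Delta$. So data at distance at most $r$ remain at distance at most $(2L+1)r^{1-\eta T}$. This gives uniqueness and the Hölder bound.

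By uniqueness, the flows of mollified potentials converge locally uniformly to $Z_t$. Hence $Z_t$ preserves measure. ∎

Put $\gamma_0=\min(\gamma,0)$ and
$$\nu_0(f)=\bar q\int\min(1,|\xi|^\gamma)f(v_*)\,dv_*,\qquad \Lambda=\nu_0(M)\asymp e^{-\Phi}\langle v\rangle^{\gamma_0}.$$
Fix $\kappa\in(\kappa_*,1)$. Under (Per) with $\gamma\ge0$ we also allow $\kappa=0$. Set
$$\lambda=\Lambda+e^{-\kappa H}.$$

**Lemma 2.2.** There are $c_*>0$ and $m\ge1$, with $m$ independent of $\kappa$, such that
$$\tfrac12\int_0^t\Lambda(Z_sz)\,ds\ge c_*\int_0^t\lambda(Z_sz)\,ds-C, \tag{3}$$
$$\int_0^t\lambda(Z_sz)\,ds\ge cH^{-m}\lambda(z)\,t-C. \tag{4}$$

*Proof.* We first show that, for every allowed $\kappa$,
$$\int_0^te^{-\Phi(X_s)}ds\ge ce^{-\kappa H}t-C. \tag{5}$$

Under (Conf), write $\kappa=2/(2+p')$ with $0<p'<p$. Then
$$\frac d{ds}(X\cdot V)\le2H-(2+p')\Phi(X)+C,\qquad |X\cdot V|\le\tau:=CH^{1/2+1/p'}.$$
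For $t\ge\tau$, the mean of $\Phi(X_s)$ on $[0,t]$ is therefore at most $\kappa H+C$, and Jensen's inequality gives (5). For $t\le\tau$, the quantity $te^{-\kappa H}$ is bounded, so (5) is trivial.

Under (Per), take small disjoint balls $B(x_0,2r_0)$ around the points of $\Sigma$. Inside such a ball, $\frac{d^2}{ds^2}|X-x_0|^2\ge cH$. So each visit lasts at most $CH^{-1/2}$. A complete visit that reaches $B(x_0,r_0)$ spends time at least $r_0(2H)^{-1/2}$ outside that smaller ball. Thus, apart from at most two incomplete visits, a fixed fraction of the time is spent in the compact set $\{\operatorname{dist}(x,\Sigma)\ge r_0\}$. This proves (5) with $\kappa=0$, and hence also (R) with $m_0=0$.

Finally, $cH^{\gamma_0/2}e^{-\Phi}\le\Lambda\le Ce^{-\Phi}$. So (5), applied with a slightly smaller $\kappa$ if $\gamma<0$, gives (3). Likewise (R) gives (4) with $m=\max(1,m_0-\gamma_0/2)$. ∎

The next computation goes back to Boltzmann; see [1, 6].

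**Lemma 2.3.** The space $\mathcal N$ is finite dimensional, and its elements are bounded by $CH^C$.

- Under (Per), it is spanned by $1$, $H$ and the functions $\mathsf b\cdot v$ with $\mathsf b\in\mathbb R^d$ and $\mathsf b\cdot\nabla\Phi\equiv0$.
- In case (a) of Proposition 1.1 with $p\ne2$, it is spanned by $1$, $H$ and the functions $\mathsf Ax\cdot v$ with $\mathsf A$ skew and $\mathsf Ax\cdot\nabla\Phi\equiv0$.

*Proof.* The listed functions are invariant under the flow, so they belong to $\mathcal N$. The space $\mathcal N$ is closed and flow invariant. By mollifying along the flow, it suffices to treat $\psi\in\mathcal N$ for which $\psi\circ Z_{-t}=\mathsf a+\mathsf b\cdot v+\mathsf c|v|^2$ is smooth in $t$. Applying $D$ gives, in distributions,
$$\nabla\mathsf c=0,\qquad\partial_i\mathsf b_j+\partial_j\mathsf b_i=-2\dot{\mathsf c}\delta_{ij},\qquad\dot{\mathsf b}+\nabla\mathsf a=2\mathsf c\nabla\Phi,\qquad\dot{\mathsf a}=\mathsf b\cdot\nabla\Phi.$$
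The lift of $\Omega$ to $\mathbb R^d$ is connected. So the first three equations give
$$\mathsf c=\mathsf c(t),\qquad \mathsf b=-\dot{\mathsf c}x+\mathsf Ax+\mathsf b_0(t),\qquad \mathsf a=2\mathsf c\Phi+\tfrac12\ddot{\mathsf c}|x|^2-\dot{\mathsf b}_0\cdot x+\mathsf a_0(t),$$
with $\mathsf A$ constant and skew. The fourth equation becomes
$$\dot{\mathsf c}(2\Phi+x\cdot\nabla\Phi)+\tfrac12\mathsf c'''|x|^2+\dot{\mathsf a}_0=\ddot{\mathsf b}_0\cdot x+(\mathsf Ax+\mathsf b_0)\cdot\nabla\Phi.$$

Under (Per), periodicity forces $\dot{\mathsf c}=0$, $\mathsf A=0$ and $\dot{\mathsf b}_0=0$. Evaluating at a minimum of $\Phi$ gives $\dot{\mathsf a}_0=0$, and so $\mathsf b_0\cdot\nabla\Phi\equiv0$.

Under (Conf), the formulas prove the first assertion. In case (a) with $p\neq2$, the odd part of the last equation for large $|x|$ gives $\mathsf b_0=0$. The even part gives $\dot{\mathsf c}=\dot{\mathsf a}_0=0$. Hence $\mathsf Ax\cdot\nabla\Phi\equiv0$. ∎

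If $F$ is a solution and $\psi\in\mathcal N$, then $\int g(t)\,\psi\circ Z_{-t}\,dz$ is constant, because $\psi\circ Z_{-t}$ is a collision invariant. Thus admissibility is preserved in time.

## 3. Collision estimates and local theory

Define
$$Kf=Q^+(M,f)+Q^+(f,M)-M\nu(f),$$
and let $K^+$ be the same operator with a plus sign on the last term. Then $Dg+\nu(F)g=Kg+Q^+(g,g)$. Since $F\ge0$,
$$D|g|+\nu(F)|g|\le K^+|g|+Q^+(|g|,|g|),\qquad \nu(F)\ge\Lambda-\nu_0(|g|). \tag{6}$$
For $0<\alpha<1$ and $k>\frac12$, put $w_{\alpha,k}=M^\alpha H^{-k}$. Also put
$$\chi_R=\min\{1,(R+1-H)_+\},\qquad \rho_R[f]=\int\chi_Rf\,dv.$$

**Lemma 3.1.** Let $w=w_{\alpha,k}$ and $\tilde w=H^{1/2}w$.

(a) There is $\sigma>0$, with $\sigma=\frac14$ if $k=1$, such that
$$K^+w\le CH^{-1/4}\lambda w,\qquad Q^+(w,w)\le CH^{-\sigma}\lambda^\alpha w,\qquad\nu_0(w)\le C\Lambda^\alpha. \tag{7}$$
Moreover $\nu(\tilde w)\le C\langle v\rangle$ and $Q^+(w,\tilde w)+Q^+(\tilde w,w)\le C\tilde w$.

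(b) For every $\eta>0$ there are $R,C$ such that every bounded $f\ge0$ satisfies
$$K^+(fw)+Q^+(w,fw)+Q^+(fw,w)+w\nu_0(fw)\le w\big(\eta\|f\|_\infty+C\rho_R[f]\big). \tag{8}$$

*Proof.* (a) The bounds for $\nu_0$ and $\nu$ are immediate. For the others, note that
$$|v_*'-v_*|=|\xi|\,|\hat\xi\cdot\omega|,\qquad |v'-v_*|=|\xi|\big(1-|\hat\xi\cdot\omega|^2\big)^{1/2}.$$
Since $q(s)\le Cs$ and $d\ge3$, for $0<r<2$ we get
$$\int q\,\big(\langle v'\rangle^{-r}+\langle v_*'\rangle^{-r}\big)\,d\omega\le C\langle v_*\rangle^r\langle\xi\rangle^{-r}.$$
Consequently
$$\iint B\big(\langle v'\rangle^{-r}+\langle v_*'\rangle^{-r}\big)\langle v_*\rangle e^{-\alpha|v_*|^2/2}\,d\omega\,dv_*\le C\langle v\rangle^{\gamma_0+1-r}. \tag{9}$$

Write $H',H_*',H_*$ for the energies at $v',v_*',v_*$, so that $H'+H_*'=H+H_*$. For $1<r<\min(2,2k)$,
$$\frac{w(v')w(v_*')}{w(v)}\le\frac{2^ke^{-\alpha H_*}}{\min(H',H_*')^k}\le Ce^{-\alpha H_*}\Phi^{r/2-k}\big(\langle v'\rangle^{-r}+\langle v_*'\rangle^{-r}\big).$$
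Use (9) and $H\le\Phi\langle v\rangle^2$. This gives the bound for $Q^+(w,w)$, with $\sigma=\min(k-\frac r2,\frac{r-1}2)$. For $k=1$ take $r=\frac32$. The gain bound with $\tilde w$ follows in the same way, because $H',H_*'\le H\langle v_*\rangle^2$.

Next, $H/H_*'\le\langle v'\rangle^2$, so
$$\frac{M(v')w(v_*')}{w(v)}=e^{-(1-\alpha)H'-\alpha H_*}\Big(\frac H{H_*'}\Big)^k\le Ce^{-\Phi}\langle v'\rangle^{-3/2}e^{-\alpha|v_*|^2/2}.$$
The same holds with $v'$ and $v_*'$ exchanged. Also $M\nu(w)/w\le Ce^{-\Phi-c|v|^2}$. By (9), $K^+w\le C\langle v\rangle^{-1/2}\Lambda w$. If $\Phi\le\frac{1+\kappa}2H$, then $|v|^2\ge(1-\kappa)H$. Otherwise $\Lambda\le CH^{-1/4}e^{-\kappa H}$. This proves (7).

(b) The term with $\nu_0$ is handled by splitting its integral at $H=R$. By (a), the other terms are at most $\eta w\|f\|_\infty$ on $\{H\ge R_0\}$, if $R_0$ is large.

On $\{H\le R_0\}$ the weight $w$ is bounded below, and the integrands are at most $CBe^{-\alpha|v_*|^2/2}\|f\|_\infty$. So for large $N$ the region $|\xi|\notin[1/N,N]$ contributes at most $\eta w\|f\|_\infty$. On the remaining region $B$ is bounded.

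Consider the image of the measure $1_{|\xi|\le N}\,d\xi\,d\omega$ under any of the maps
$$y=v-v'=(\xi\cdot\omega)\omega,\qquad y=v-v_*'=\xi-(\xi\cdot\omega)\omega,\qquad y=\xi.$$
It is rotation invariant, and fixing $\omega$ shows that $|y|$ has a bounded density. Its density is therefore at most $C|y|^{1-d}1_{|y|\le N}$. Hence what remains is at most
$$C\int_{|y|\le N}|y|^{1-d}f(x,v-y)\,dy.$$
Removing a small ball around $y=0$ and renaming $\eta$ proves (8). ∎

The same change of variables shows that
$$Kf=e^{-\Phi(x)}\int\mathsf k(v,y)f(x,y)\,dy,\qquad\text{where }\int|\mathsf k(v,y)|e^{-\alpha|y|^2/2}dy<\infty\ \text{ for each }v. \tag{10}$$

**Lemma 3.2.** Solutions are unique. If $0\le F_0\le Nw$, where $w=w_{\alpha,k}$, there is a solution with $F\le(N+1)w$ on a time interval whose length depends only on $N$ and $w$.

*Proof.* Consider the map
$$F\longmapsto F_0e^{-\int_0^t\nu(F)}+\int_0^te^{-\int_s^t\nu(F)}Q^+(F,F)\,ds,$$
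with all terms evaluated along characteristics. Since $Q^+(w,w)\le Cw$, for short times it preserves the set $\{0\le F\le(N+1)w\}$. This set is complete for the distance $\|(F-G)/\tilde w\|_\infty$. The bounds for $\tilde w$ in Lemma 3.1(a), together with $\langle v\rangle w\le C\tilde w$, make the map a contraction for short times.

Any two solutions are bounded by a multiple of one such weight on a bounded time interval. So the same estimate gives uniqueness. ∎

## 4. Smoothing without differentiating the flow

We use the averaging lemma of DiPerna and Lions [13]. If $u,f_0,f_1\in L^2_{t,x,v}$ satisfy
$$\partial_tu+v\cdot\nabla_xu=f_0+\operatorname{div}_vf_1,$$
then for each $\varphi\in C_c^\infty(\mathbb R^d)$,
$$\Big\|\int u\varphi\,dv\Big\|_{H^{1/4}_{t,x}}\le C_\varphi\big(\|u\|_2+\|f_0\|_2+\|f_1\|_2\big). \tag{11}$$
By localisation this also holds on the torus. By Lemma 2.1, equations along characteristics also hold in distributions.

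Define the positive operator
$$\mathcal T_Rf(t,z)=\int_0^t\rho_R[f](s,X_{s-t}z)\,ds.$$
It increases with $R$.

**Lemma 4.1.** Let $J=8d+13$. For all $R,T,\eta>0$ there is $C$ such that every bounded $f\ge0$ on $[0,T]\times\Omega\times\mathbb R^d$ satisfies
$$\sup_{t\le T}\|\mathcal T_R^Jf(t)\|_\infty\le\eta\|f\|_\infty+C\|\chi_Rf\|_{L^1_{t,x,v}}.$$

*Proof.* For functions $\rho(t,x)$ on $\mathbb R\times\mathbb T^d$ or $\mathbb R\times\mathbb R^d$, set
$$u=\chi_R\int_0^T\rho(t-s,X_{-s}(x,v))\,ds,\qquad\mathcal A\rho=\int u\,dv.$$
The operator $\mathcal A$ is bounded on $L^2$ and on $L^\infty$. We have
$$Du=\chi_R\big[\rho(t,x)-\rho(t-T,X_{-T})\big],$$
and $\nabla\Phi$ is bounded on the support of $\chi_R$. So (11) shows that $\mathcal A$ maps $L^2$ to $H^{1/4}$. If $P_r$ denotes mollification in $(t,x)$ at scale $r\le1$, then
$$\|(1-P_r)\mathcal A\|_{L^2\to L^2}\le Cr^{1/4}.$$

The cutoff $\chi_R$ is Lipschitz. By Lemma 2.1, $\mathcal A$ therefore maps $C^{0,\beta}$ to $C^{0,\beta\zeta}$ for all $0<\beta\le1$ and $0<\zeta<1$. In particular, each power of $\mathcal A$ maps $C^{0,1}$ to $C^{0,1/2}$.

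Put $n=J-1=8d+12$ and
$$\rho^{(r)}=\mathcal A^n\rho-\big((1-P_r)\mathcal A\big)^n\rho=\sum_{j=0}^{n-1}\mathcal A^{n-1-j}P_r\mathcal A\big((1-P_r)\mathcal A\big)^j\rho.$$
The two expressions give, respectively,
$$\|\mathcal A^n\rho-\rho^{(r)}\|_2\le Cr^{2d+3}\|\rho\|_2,\qquad\|\rho^{(r)}\|_{C^{0,1/2}}\le Cr^{-1}\|\rho\|_\infty.$$
Averaging over balls of radius $\ell\le1$ in $d+1$ variables gives
$$\|\varphi\|_\infty\le C\ell^{1/2}\|\varphi\|_{C^{0,1/2}}+C\ell^{-(d+1)/2}\|\varphi\|_2.$$
We may assume $\eta\le1$. Taking $\ell=\eta^2r^4$, we obtain
$$\|\rho^{(r)}-\rho^{(r/2)}\|_\infty\le r\big(C\eta\|\rho\|_\infty+C_\eta\|\rho\|_2\big).$$
The function $\rho^{(1)}$ obeys the same bound with $r=1$. Summing over dyadic $r$, and using $\|\rho\|_2^2\le\|\rho\|_1\|\rho\|_\infty$, we get
$$\|\mathcal A^n\rho\|_\infty\le C\eta\|\rho\|_\infty+C_\eta\|\rho\|_1.$$
Apply this to $\rho=\rho_R[f]$, extended by zero. On $[0,T]$ we have $\rho_R[\mathcal T_R^nf]=\mathcal A^n\rho$, so $\mathcal T_R^Jf\le T\|\mathcal A^n\rho\|_\infty$. ∎

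## 5. The barrier

We write the norm of the data as $\|g_0\|=\|g_0/w_0\|_\infty$, and use the barrier
$$W=\min(W_1,W_2),\qquad W_i=\langle t\rangle^{-b_i}w_i,\qquad w_i=w_{\alpha_i,k}.$$

**Parameters for Theorem 1.** Take $\kappa=0$, $\alpha_1=\alpha_2=\theta$, $b_1=b_2=1$ and $w_0=w_{\theta,k}$.

**Parameters for Theorem 2.** Take $w_0=M^\theta$ and $k=1$. With $m$ from Lemma 2.2, set
$$b_1=\frac1{16m},\qquad\theta_0=1-(1-\kappa_*)b_1.$$
Choose $\kappa>\kappa_*$ and $\theta'<\theta$ so close to $\kappa_*$ and $\theta$ that
$$(1-\kappa)b_1>1-\theta',\qquad\alpha+\kappa b\le\theta'.$$
Put $\alpha_2=\alpha$, and define $\alpha_1$ and $b_2$ by
$$\alpha_1+\kappa b_1=\alpha_2+\kappa b_2=\theta'.$$
Then $\frac{15}{16}<\alpha_1<1$ and $b_2\ge\max(b,b_1)$.

In both cases,
$$\alpha_i+b_i>1\quad(i=1,2),\qquad c_Tw_1\le W\le w_1\quad\text{on }[0,T]. \tag{12}$$

Along the characteristic that passes through $z$ at time $t$, define
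$$E(s,t)=\exp\Big(-c_*\int_s^t\lambda\Big),\qquad\mathcal Df(t,z)=\int_0^tE(s,t)f(s,Z_{s-t}z)\,ds.$$

**Lemma 5.1.** There is $\delta>0$ such that
$$E(0,t)w_0+\mathcal DQ^+(W,W)\le C\langle t\rangle^{-\delta}W,\qquad\mathcal DK^+W\le CH^{-\delta}W. \tag{13}$$
Moreover, for $0\le a\le\bar a$,
$$\exp\Big(-\int_s^t\big(\Lambda-a\nu_0(W)\big)\Big)\le C_{\bar a}E(s,t). \tag{14}$$

*Proof.* By (7) and Young's inequality,
$$a\nu_0(W)\le\tfrac12\Lambda+C_{\bar a}\langle t\rangle^{-b_1/(1-\alpha_1)}.$$
The last term is integrable in time by (12). So (3) gives (14).

For the parameters of Theorem 1 we have $\lambda\asymp1$, and (13) follows at once from (7). We now take the parameters of Theorem 2. It suffices to prove (13) with each of $W_1$ and $W_2$ on the right.

*The initial term.* Since $\lambda\ge e^{-\kappa H}$, for every $\beta\ge0$ we have
$$E(s,t)\le C_\beta\langle t-s\rangle^{-\beta}e^{\kappa\beta H}. \tag{15}$$
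Taking $\beta=b_i+\delta$ with $\delta<\theta-\theta'$ gives the bound for $E(0,t)w_0$.

*Comparison with $W_1$.* We have $\int_0^tE^{1/2}\lambda\,ds\le2/c_*$. By Hölder's inequality, for every interval $I\subset[0,t]$ and $0\le r\le1$,
$$\int_IE^{1/2}\lambda^r\,ds\le C|I|^{1-r}. \tag{16}$$
We claim that, for $0<2\beta\le r\le1$,
$$\mathcal D\big[\lambda^r\langle s\rangle^{r-1-\beta}\big]\le CH^{2m\beta}\langle t\rangle^{-\beta}. \tag{17}$$
We may assume $t\ge2$. The part $s\ge t/2$ is bounded by (16). For $s\le t/2$, apply (4) starting at time $s$. Writing $\lambda(s)=\lambda(Z_{s-t}z)$, we get
$$E(s,t)^{1/2}\le Ce^{-cH^{-m}\lambda(s)t}\le C\Big(\frac{H^m}{\lambda(s)t}\Big)^{2\beta}.$$
Now use (16) with exponent $r-2\beta$. The part with $s\le t/2$ and $S\le\langle s\rangle<2S$ contributes at most
$$CH^{2m\beta}t^{-2\beta}S^{r-1-\beta}S^{1-r+2\beta}=CH^{2m\beta}t^{-2\beta}S^\beta.$$
Summing over dyadic $S\le t$ proves (17).

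Apply (17) first with $(r,\beta)=(1,b_1)$. Then apply it with $r=\alpha_1$ and $\beta=2b_1+\alpha_1-1\in(b_1,2b_1)$. Since $2mb_1=\frac18$, (7) gives
$$\mathcal DK^+W\le CH^{-1/8}W_1,\qquad\mathcal DQ^+(W,W)\le C\langle t\rangle^{1-\alpha_1-b_1}W_1.$$

*Comparison with $W_2$.* Split each Duhamel integral at $t/2$. The early part is $E(t/2,t)$ times the same integral at time $t/2$, which we have just bounded. By (15) with $\beta=b_2-b_1$,
$$E(t/2,t)W_1(t/2)\le CW_2(t).$$
For the late parts use $W\le W_2$, (7) and (16). They are at most $CH^{-1/4}W_2$ and $C\langle t\rangle^{1-\alpha_2-b_2}W_2$, respectively. By (12), this proves (13). ∎

## 6. Large amplitudes on bounded time intervals

In the next lemma it is essential that $\Gamma$ depends on neither $\bar a$ nor $T$.

**Lemma 6.1.** For every $A$ there is $\Gamma\ge1$ with the following property. For all $\bar a,T>0$ there is $\varepsilon>0$ such that, if
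$$\|g_0\|\le A,\qquad0<a\le\bar a,\qquad\|g_0\|_1\le\varepsilon a,\qquad|g|\le aW\ \text{ on }[0,t_*]\subset[0,T],$$
then $|g|\le(\Gamma\|g_0\|+a/4)W$ on $[0,t_*]$.

*Proof.* Let $h=|g|/W$ on $[0,t_*]$, and $h=0$ afterwards. We prove the following statement by induction on $j$.

> There is $\Gamma_j=\Gamma_j(A)$ such that for all $\bar a,T,\eta>0$ there are $R,C$ with
> $$h\le\Gamma_j\|g_0\|+\eta a+C\,\mathcal T_R^jh. \tag{18}$$

For $j=0$ take $\Gamma_0=0$ and $C=1$. Assume the statement for $j$, and put
$$\mu=\Gamma_j\|g_0\|,\qquad f=(h-\mu)_+\le a.$$
Then $h\le\mu+f$ and $h(v')h(v_*')\le\mu^2+af(v')+af(v_*')$. So (6) gives
$$D|g|+\big(\Lambda-\mu\nu_0(W)\big)|g|\le\mu K^+W+\mu^2Q^+(W,W)+\mathcal R,$$
where
$$\mathcal R=K^+(fW)+aQ^+(W,fW)+aQ^+(fW,W)+aW\nu_0(fW).$$
By (8) and (12), for any $\eta'>0$ there are $R',C'$ with
$$\mathcal R\le(1+\bar a)w_1\big(\eta'a+C'\rho_{R'}[f]\big).$$
Integrate along characteristics, using (13) and (14) with $\mu\le\Gamma_jA$. For $\eta'$ small enough we obtain
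$$h\le C_j(\|g_0\|+\mu+\mu^2)+\tfrac12\eta a+C''\mathcal T_{R'}f,$$
where $C_j$ depends only on $\Gamma_jA$.

By the induction hypothesis, for any $\eta''>0$ we have $f\le\eta''a+C\mathcal T_R^jh$ for some $C$ and $R\ge R'$. Since $\mathcal T_{R'}1$ is bounded on $[0,T]$, a small $\eta''$ gives (18) for $j+1$, with
$$\Gamma_{j+1}=C_j(1+\Gamma_j+\Gamma_j^2A).$$

Take $j=J$ and apply Lemma 4.1. Since $W$ is bounded below on $[0,T]\times\operatorname{supp}\chi_R$,
$$h\le\Gamma_J\|g_0\|+\frac a8+C\sup_{t\le t_*}\|g(t)\|_1.$$
Finally, integrate (6) over phase space. For every $L\ge1$,
$$\frac d{dt}\|g\|_1\le\int\big(3\nu(M)+\nu(|g|)\big)|g|\,dz\le C\int\langle v\rangle|g|\,dz\le CL\|g\|_1+Cae^{-cL^2}.$$
Hence $\|g(t)\|_1\le ae^{CLT}(\varepsilon+CTe^{-cL^2})$. Choose $L$ large and then $\varepsilon$ small. ∎

## 7. Ancient solutions of the linearised equation

In this section $w=w_{\alpha,k}$ is any weight from §3. The operator $K$ and composition with the flow are weak-$*$ continuous on $\{|u|\le Cw\}$. So the equations below, written along characteristics, pass to weak-$*$ limits. We always take the representative of the limit that is continuous along almost every characteristic. Orthogonality to $\mathcal N$ also passes to the limit, by Lemma 2.3.

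**Lemma 7.1.** Let $u_n$ be defined on $[-T_n,0]$, with $T_n\to\infty$. Suppose that
$$Du_n+\nu(M)u_n=Ku_n+r_n,\qquad|u_n|\le Cw,\qquad\|r_n\|_\infty\to0.$$
If $u_n\to0$ weak-$*$, then $u_n(0)\to0$ in $L^\infty(\{H\le R\})$ for every $R$.

*Proof.* Apply (11) after a smooth cutoff. For $\varphi\in C_c^\infty(\mathbb R^d)$, this shows that $\int u_n\varphi\,dv\to0$ in $L^1_{\rm loc}$. Approximating the kernel in (10) for fixed $v$, and then using dominated convergence in $v$, gives $Ku_n\to0$ in $L^1_{\rm loc}$.

On $\{H\le R_0\}$ we have $\nu(M)\ge c(R_0)>0$. So for fixed $T_0,\tau>0$ and large $n$, on $[-T_0,0]\times\{H\le R_0\}$,
$$|u_n(t,z)|\le Ce^{-c(R_0)\tau}+\tau\|r_n\|_\infty+\int_{t-\tau}^t|Ku_n|(s,Z_{s-t}z)\,ds. \tag{19}$$
Letting $n\to\infty$ and then $\tau\to\infty$ shows that $h_n=|u_n|/w$ tends to zero in $L^1$ on every such set.

Let $\mathcal T_{R,T}$ be the operator $\mathcal T_R$ with initial time $-T$. We claim that for every $j\ge1$ and all $R_0,T_0,\eta$ there are $R$, $T\ge T_0$ and $C$ such that, for large $n$,
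$$h_n\le\eta+C\,\mathcal T_{R,T}^jh_n\qquad\text{on }[-T_0,0]\times\{H\le R_0\}.$$
For $j=1$ this follows from (19) and (8). The term $\mathcal T_{R,T}h_n$ involves only the values of $h_n$ on $[-T,0]\times\{H\le R+1\}$. Inserting the claim for $j$ on that set, with a smaller $\eta$, gives the claim for $j+1$.

Now take $j=J$ and apply Lemma 4.1. ∎

**Lemma 7.2.** Suppose that $Du+\nu(M)u=Ku$ on $(-\infty,0]$, that $|u|\le Cw$, and that $\int u(t)\psi\,dz=0$ for all $t$ and all $\psi\in\mathcal N$. Then $u=0$.

*Proof.* We may assume $|u|\le w$. We first improve the weight. By (3) and Duhamel's formula,
$$|u|\le\mathcal G|u|:=C\int_{-\infty}^tE(s,t)\,K^+|u|\,ds.$$
Let $\bar w=w_{3/4,1}$. By (7), there is $R$ such that $\mathcal Gw\le w/2$ and $\mathcal G\bar w\le\bar w/2$ on $\{H\ge R\}$. Choose $C_1$ with $w\le C_1\bar w$ on $\{H\le R\}$. By induction, $|u|\le C_1\bar w+2^{-j}w$ for every $j$. Hence $|u|\le C_1\bar w$.

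Therefore $\mathcal E(t)=\int u^2M^{-1}dz$ is bounded. With $\varphi=u/M$, the usual symmetrisation gives
$$\mathcal E'(t)=-\frac12\int BMM_*\,(\varphi'+\varphi_*'-\varphi-\varphi_*)^2\,d\omega\,dv_*\,dz.$$
So $\mathcal E$ is nonincreasing, and the dissipation on the right is integrable over $(-\infty,0]$.

A subsequence of the translates $u(\cdot-n)$ converges weak-$*$ to a solution $u_\infty$ defined for all real times. By weak lower semicontinuity, its dissipation vanishes. Hence $u_\infty/M$ is a combination of $1,v,|v|^2$ for almost every $(t,x)$, by the classical description of collision invariants [14]. (If $q$ vanishes for some angles, the Funk–Hecke formula shows that zero dissipation still makes $\varphi+\varphi_*$ constant on almost every collision sphere.)

It follows that $Du_\infty=0$, so $u_\infty(t)=M\,\psi\circ Z_{-t}$ for some $\psi\in L^2(M\,dz)$. By continuity in $t$, we have $\psi\in\mathcal N$. Orthogonality then gives $\psi=0$.

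By Lemma 7.1 and the bound $|u|\le C_1\bar w$, we get $\mathcal E(-n)\to0$ along the subsequence. Since $\mathcal E$ is nonnegative and nonincreasing, it vanishes identically. ∎

## 8. Proofs of Theorems 1 and 2

**Proposition 8.1.** For every $A$ there are $\varepsilon,C>0$ such that each admissible $F_0$ with $\|g_0\|\le A$ and $\|g_0\|_1\le\varepsilon$ has a global solution with $|g|\le C\|g_0\|W$.

*Proof.* Take $\Gamma$ from Lemma 6.1, enlarged so that $w_0\le\Gamma W(0)$, and put $\bar a=4\Gamma A$.

*Claim.* There is $\varepsilon_1>0$ such that, if $F_0$ is admissible, $a>0$ and
$$4\Gamma\|g_0\|\le a\le\bar a,\qquad\|g_0\|_1\le\varepsilon_1a,$$
then the solution is global and $|g|\le aW$.

The claim implies the proposition. Take $\varepsilon=\varepsilon_1\bar a$ and, for $g_0\neq0$,
$$a=\max\big(4\Gamma\|g_0\|,\ \|g_0\|_1/\varepsilon_1\big).$$
Then $a\le\bar a$, and $a\le C\|g_0\|$ because $w_0\in L^1$.

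To prove the claim, apply Lemma 3.2 with the weight $w_1$. By (12), the solution continues as long as
$$N(t)=\sup_{s\le t}\|g(s)/W(s)\|_\infty$$
stays bounded. The function $N$ is continuous, since (6) and (7) give $D|g|\le Cw_1$ locally in time. Also $N(0)\le a/4$.

Suppose the claim fails. Then there are solutions $g_n$ with admissible data, numbers $a_n$ with $4\Gamma\|g_n(0)\|\le a_n\le\bar a$, and times $t_n$, such that
$$\frac{\|g_n(0)\|_1}{a_n}\to0,\qquad|g_n|\le a_nW\ \text{ on }[0,t_n],\qquad\Big\|\frac{g_n(t_n)}{W(t_n)}\Big\|_\infty>\frac34a_n. \tag{20}$$
Lemma 6.1 forces $t_n\to\infty$.

*High energies.* By (6), (13) and (14),
$$|g_n(t_n)|\le C_{\bar a}\big(\langle t_n\rangle^{-\delta}+H^{-\delta}\big)a_nW(t_n).$$
So there is $R$ such that, for large $n$, we have $|g_n(t_n)|\le\frac12a_nW(t_n)$ on $\{H\ge R\}$.

*Bounded energies.* For $-t_n/2\le s\le0$, put
$$u_n(s)=a_n^{-1}\langle t_n\rangle^{b_2}g_n(t_n+s).$$
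Then $|u_n|\le2^{b_2}w_2$ and
$$Du_n+\nu(M)u_n=Ku_n+a_n\langle t_n\rangle^{-b_2}Q(u_n,u_n).$$
The last term tends to zero in $L^\infty$. By Lemma 7.2, every weak-$*$ limit point of $u_n$ is zero. By Lemma 7.1, $u_n(0)\to0$ uniformly on $\{H\le R\}$. On that set $\langle t_n\rangle^{b_2}W(t_n)\ge w_1\ge c_R>0$. So $|g_n(t_n)|\le\frac12a_nW(t_n)$ there too, for large $n$.

These two bounds contradict (20). ∎

*Proof of Theorem 2.* Apply Proposition 8.1 and use $W\le W_2\le\langle t\rangle^{-b}M^\alpha$. Uniqueness is Lemma 3.2. ∎

*Proof of Theorem 1.* Proposition 8.1 gives $\|g(t)\|\le C_A\langle t\rangle^{-1}\|g_0\|$, with the same norm on both sides. The case $A=1$ yields $\delta_0,T_0>0$ such that any admissible perturbation of norm at most $\delta_0$ has its norm at least halved after time $T_0$. In between, its norm grows by at most a fixed factor.

Admissibility is preserved, so iteration gives exponential decay at the rate $\lambda_0=(\log2)/T_0$. For general $A$, the norm falls below $\delta_0$ after a time depending only on $A$, and the same iteration applies. ∎

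## 9. Examples and sharpness

*Proof of Proposition 1.1.* A profile of order $p$ satisfies $r\phi'/\phi\to p$, which gives the first condition in (Conf). In both cases $|\nabla\Phi|\le C\Phi$. So $\Phi(X_s)$, and each summand in case (b), has time derivative bounded by $CH^{3/2}$. It remains to verify (R).

(a) Let $y=|X|^2$. Outside a large ball $\{|x|\le r_0\}$,
$$\ddot y=4H-G(y),\qquad G(r^2)=4\phi(r)+2r\phi'(r).$$
There, since $r\le CH^{1/p}$ on the orbit,
$$G'(r^2)=\frac{3\phi'(r)}r+\phi''(r)\ge cr^{p-2}\ge cH^{-2/p}.$$
The function $\dot y$ solves $(\dot y)''+G'(y)\dot y=0$. By Sturm comparison, it has two zeros in any interval of length $\tau=CH^{1/p}\ge1$ that the orbit spends outside the ball. If this happens, reflection at the two zeros and uniqueness for the equation of $y$ show that $y$ is periodic for all time, with a period at most $2\tau$.

Thus either the orbit meets the ball in every interval of length $\tau$, or $\Phi(X_s)$ has a period at most $2\tau$. In both cases every interval of length $2\tau$ contains a time at which $\Phi(X_s)\le\Phi(x)+C$. With a larger $C$, this bound persists on a subinterval of length $H^{-3/2}$. Hence (R) holds with $m_0=\frac32+\frac1p$.

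(b) We may assume each $\phi_j\ge0$. The components $X^j$ move independently, each with energy at most $H$. A component whose energy is below a fixed large constant has bounded potential energy and can be ignored.

For any other component, $y=|X^j|^2$ satisfies $\ddot y\ge1$ inside the ball from (a). An interval on which $\dot y\ne0$ then consists of a part of bounded length inside the ball and a part of length at most $CH^{1/p}$ outside it. So $\dot y$ has two zeros at distance at most $CH^{1/p}$.

At a zero of $\dot y$, an orthogonal map fixes $X^j$ and reverses $V^j$. By uniqueness, $y$ is even about that time. Hence $y$ has a period $P_j\le CH^{1/p}$.

Cut each circle $\mathbb R/P_j\mathbb Z$ into arcs of length at most $H^{-3/2}$. This cuts their product into at most $CH^{m_0}$ boxes, where $m_0=d(\frac32+\frac1p)$. The curve $s\mapsto(s\bmod P_j)_j$ occupies one of these boxes for a set $I\subset[0,t]$ of measure at least $ctH^{-m_0}$. Every $s\in I-\inf I$ lies within $H^{-3/2}$ of each lattice $P_j\mathbb Z$. For such $s$ we have $\Phi(X_s)\le\Phi(x)+C$, which proves (R). ∎

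*Proof of Theorem 3.* Since $\mathcal N$ is finite dimensional, there is a bounded, compactly supported $\varphi$ with the same moments against $\mathcal N$ as $M^\theta$. For small $\epsilon>0$, the datum
$$F_0=M+\epsilon(M^\theta-\varphi)$$
is admissible. Because $\theta>\theta_0>\kappa_*$, Theorem 2 applies with some $b'>1$ and $\alpha'>0$ once $\epsilon$ is small enough. Hence
$$\nu(F)(s)\le C\langle v\rangle\big(e^{-\Phi}+\langle s\rangle^{-b'}e^{-\alpha'\Phi}\big). \tag{21}$$

For the homogeneous potential $c_1|x|^p$, a circular orbit of energy $1$ has potential energy $\kappa_*$. Its radius is the strict minimum of the effective radial potential. Fix a small $\delta>0$. Conservation of energy and angular momentum gives a nonempty open set $U$ of initial points whose orbits have energy at most $1+\delta$ and potential energy always at least $\kappa_*-\delta$.

For large $\mathsf E$, put
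$$U_{\mathsf E}=\{(\mathsf E^{1/p}x,\mathsf E^{1/2}v):(x,v)\in U\}.$$
Then $|U_{\mathsf E}|\ge|U|$. By scaling, the orbits of $\Phi$ starting in $U_{\mathsf E}$ satisfy
$$H\le(1+\delta)\mathsf E+C,\qquad\Phi(X_s)\ge(\kappa_*-\delta)\mathsf E-C\quad\text{for all }s.$$

Given a large $t$, define $\mathsf E$ by $t=e^{(\kappa_*-2\delta)\mathsf E}$. By (21), $\int_0^t\nu(F)\,ds\le1$ along these orbits. Dropping the gain term in (1), we find that on $Z_t(U_{\mathsf E})$,
$$M^{-\alpha}g(t)\ge e^{-1}\epsilon M^{\theta-\alpha}-M^{1-\alpha}\ge c\,t^{-(\theta-\alpha)(1+\delta)/(\kappa_*-2\delta)}.$$
This set has measure at least $|U|$. Since $\delta$ is arbitrary, the theorem follows. ∎

## References

1. C. Kim, *Boltzmann equation with a large potential in a periodic box*, Comm. Partial Differential Equations 39 (2014); arXiv:1102.4002.
2. G. Wang, Y. Wang, *Global stability of Boltzmann equation with large external potential for a class of large oscillation data*, J. Differential Equations 267 (2019); arXiv:1811.06153.
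3. J. Kim, D. Lee, *On the large amplitude solution of the Boltzmann equation with large external potential and boundary effects*, arXiv:2409.16814.
4. M. Tabata, *Decay of solutions to the Cauchy problem for the linearized Boltzmann equation with an unbounded external-force potential*, Transport Theory Statist. Phys. 23 (1994).
5. R. Duan, W.-X. Li, *Hypocoercivity for the linear Boltzmann equation with confining forces*, arXiv:1112.1457.
6. K. Carrapatoso, J. Dolbeault, F. Hérau, S. Mischler, C. Mouhot, C. Schmeiser, *Special macroscopic modes and hypocoercivity*, J. Eur. Math. Soc. (2024).
7. L.-B. He, J. Ji, W.-W. Li, *Equilibria and linear stability for the Boltzmann equation with radial anharmonic confining potentials*, arXiv:2607.20025.
8. C. Cao, L.-B. He, J. Ji, *On Landau equation with harmonic potential: nonlinear stability of time-periodic Maxwell–Boltzmann distributions*, arXiv:2407.07659.
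9. M. P. Gualdani, S. Mischler, C. Mouhot, *Factorization of non-symmetric operators and exponential H-theorem*, Mém. Soc. Math. Fr. 153 (2017).
10. R. Duan, Y. Wang, *The Boltzmann equation with large-amplitude initial data in bounded domains*, Adv. Math. 343 (2019); arXiv:1703.07978.
11. Y. Guo, *Decay and continuity of the Boltzmann equation in bounded domains*, Arch. Ration. Mech. Anal. 197 (2010).
12. M. Iacobelli, *A new perspective on Wasserstein distances for kinetic problems*, Arch. Ration. Mech. Anal. 244 (2022).
13. R. J. DiPerna, P.-L. Lions, *Global weak solutions of Vlasov–Maxwell systems*, Comm. Pure Appl. Math. 42 (1989).
14. C. Cercignani, R. Illner, M. Pulvirenti, *The Mathematical Theory of Dilute Gases*, Springer, 1994.
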